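\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathbf{e}}

\begin{document}
\parindent 0pc
\parskip 6pt

\title[Symmetry of spacetimes with dust]{Symmetry of stationary axisymmetric spacetimes with dust and black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We deal with stationary, axisymmetric, asymptotically flat solutions of the Einstein equations containing rotating dust of compact support and finitely many nondegenerate black holes.\\
After splitting off the singular part of the solution, we obtain weak and strong comparison principles with bounded coefficients and apply the \emph{Moving Plane Method}. We find that there is at most one black hole, that the dust lies in a plane, and that this is a plane of symmetry. In particular there are no rotating dust stars, whatever the rotation law.
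\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the reflection symmetry of solutions of the singular elliptic system
\begin{equation}\label{problem}
\begin{cases}
\Delta(F+\omega)=\dfrac{|\nabla(F+\omega)|^2}{F}+F\,S_+ & \text{in }\R^3\setminus\Gamma,\\[3mm]
\Delta(F-\omega)=\dfrac{|\nabla(F-\omega)|^2}{F}+F\,S_- & \text{in }\R^3\setminus\Gamma,
\end{cases}
\qquad F=\frac{e^u}{\rho}.
\end{equation}
Here $x=(x_1,x_2,z)$, $\rho=(x_1^2+x_2^2)^{1/2}$ and $\Gamma=\{\rho=0\}$. The unknowns $u,\omega$ depend only on $(\rho,z)$, the sources $S_\pm$ are nonnegative Radon measures, and the equations hold in the sense of distributions. We denote by $K$ the closure in $\R^3$ of the support of $S_++S_-$.

These are the main Einstein equations for a metric in Weyl coordinates,
\begin{equation}\label{metric}
g=-e^u\,dt^2+\rho^2e^{-u}(d\varphi-\omega\,dt)^2+e^{2\mu}(d\rho^2+dz^2),
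\end{equation}
when the matter is \emph{rotating dust}. This means that the energy-momentum tensor is $\epsilon\,U\otimes U$, where $\epsilon\ge0$ and $U$ is a unit timelike vector proportional to $\partial_t+\Omega\,\partial_\varphi$. The angular velocity $\Omega$ may vary from point to point. In vacuum, the form \eqref{problem} of the equations can be found in \cite{Cha}.

Nondegenerate black holes are represented by $n\geq0$ disjoint segments
\[
H_i=\{\zeta\e: a_i\le\zeta\le b_i\},\qquad \e=(0,0,1),\qquad b_{i+1}<a_i<b_i,
\]
so that $H_1$ is the highest one. We put $H=\bigcup_i H_i$ and write
\begin{equation}\label{decomposition}
u=u_0+w,\qquad u_0=\sum_{i=1}^n u_{0,i},\qquad u_{0,i}(x)=-\int_{a_i}^{b_i}\frac{d\zeta}{|x-\zeta\e|}.
\end{equation}
The function $u_0$ solves the purely singular problem, with no rotation and no matter \cite{BW}. We shall work under the following assumptions.
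\begin{itemize}
\item[$(H_1)$] $K$ is compact and $K\cap H=\emptyset$. The functions $w$ and $\omega$ are locally Lipschitz in $\R^3$. Near $H_i$ we have $\omega=\Omega_i+e^u\theta_i$, with $\Omega_i$ constant and $\theta_i$ Lipschitz.
\item[$(H_2)$] $|x|\,|w|+|x|^2|\omega|+|x|^3|\nabla\omega|\le C$ for $|x|$ large.
\item[$(H_3)$] For each $i$, the function $w_i=u-u_{0,i}$ satisfies $w_i(a_i\e)=w_i(b_i\e)$.
\item[$(H_4)$] With $\delta_hf(x)=f(x+h\e)-f(x-h\e)$, at every $x\in K$
\[
\liminf_{h\to0^+}\frac{\delta_hu(x)-\rho\,e^{-u(x)}\,|\delta_h\omega(x)|}{h}\le0 .
\]
\end{itemize}
The conditions at $H_i$ in $(H_1)$ are a weak form of the usual ones at a nondegenerate horizon, where $w$ and $\theta_i$ are smooth functions of $|x-a_i\e|$ and $|x-b_i\e|$; see \cite{Bar,Car,CC}. Condition $(H_2)$ is a weak form of asymptotic flatness. We show in Section \ref{proofs} that $(H_3)$ follows from the absence of conical singularities, and $(H_4)$ from the geodesic motion of the dust. Thin layers, several dust streams and ergoregions are all allowed.

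In Newtonian gravity a rotating fluid body in equilibrium has an equatorial plane of symmetry \cite{Lic}. Moreover a dust body of positive volume cannot be in equilibrium, since nothing opposes gravity in the direction of the axis. In general relativity this argument fails, because frame dragging produces a vertical force which may be repulsive. Bonnor \cite{Bon} found a rotating dust cloud, which however is singular at its centre, and Neugebauer and Meinel \cite{NM} found a regular infinitely thin disc. Whether a regular dust body of positive volume exists is the question in the title of Pfister's paper \cite{Pf}. Negative answers under additional assumptions are given in \cite{Cap,Gur,Pf}; to our knowledge the general case has remained open. The relativistic version of the symmetry theorem is conjectured, and in practice it is assumed; see \cite{Lin,MAKNP}.

The same repulsive force is at the origin of the balance problem for several black holes in vacuum. Equilibrium was excluded in the static case in \cite{BM}, in symmetric or limiting configurations in \cite{LT,W2}, and for two black holes in \cite{NH}. We also recall a 2026 announcement by Q.~Han, M.~Khuri, G.~Weinstein and J.~Xiong, which we have not been able to check, that excludes any number $n\ge2$ of horizons in vacuum, degenerate ones included, by a maximum principle for the conformal factor. We therefore claim no priority for the case $K=\emptyset$. Our argument is independent of these works.

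We rely on the \emph{Moving Plane Method} \cite{GNN,BN}, in the form given to it by Canino, Grandinetti and Sciunzi \cite{CGS} for the equation $-\Delta u=u^{-\gamma}+f(u)$. Following \cite{CD}, they subtract the solution $u_0$ of the purely singular problem and prove its monotonicity separately. An elementary inequality then shows that the singular terms have a favourable sign when the solution is compared with its reflection. We carry this scheme over to \eqref{problem}, where the obstacles are the following:
\begin{itemize}
\item[-] $F$ vanishes on the horizons and is infinite on the rest of the axis, so that the coefficients of the linearized system are of order $\rho^{-2}$;
\item[-] the system is cooperative in $F\pm\omega$, but its zero order terms have the wrong sign for the maximum principle.
\end{itemize}

Our main result is the following.

\begin{thm}\label{main}
Let $(u,\omega)$ be a solution of \eqref{problem} satisfying $(H_1)$--$(H_4)$, with $H\cup K\neq\emptyset$. Then $n\le1$, and there is a plane $\{z=\lambda_0\}$ which contains $K$, bisects $H$ if $n=1$, and with respect to which $u$ and $\omega$ are even. Moreover
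\begin{equation}\label{monotone}
\partial_zF>|\partial_z\omega|\qquad\text{for } z>\lambda_0,\ \rho>0 .
\end{equation}
\end{thm}

Let us call \eqref{metric} a \emph{regular dust spacetime} if it solves the Einstein equations for rotating dust in geodesic motion and the following hold: the density $\epsilon$ is a bounded function with compact support disjoint from $H$; $u$ and $\omega$ are $C^1$ outside $H$ and satisfy $(H_1)$, $(H_2)$; each $H_i$ represents a smooth nondegenerate Killing horizon, without conical points.

\begin{thm}\label{nodust}
In a regular dust spacetime $\epsilon=0$ almost everywhere, and $n\le 1$.
\end{thm}

This answers the question of \cite{Pf} in the negative for every rotation law, density and topology of the body. It also excludes dust tori around a black hole. When $n=1$ the spacetime is then Kerr, by \cite{Car,Rob}. The disc of \cite{NM} shows that $K$ need not be empty in Theorem \ref{main}. Degenerate horizons, electromagnetic fields and fluids with pressure are not covered.

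The proof is organized in three steps.
\begin{itemize}
\item[(i)] In Section \ref{singular} we prove the monotonicity of $u_0$ under reflections. By \eqref{decomposition}, it gives an upper bound for a scalar function $v_\lambda$ which compares the light cones at a point and at its mirror image.
\item[(ii)] In Section \ref{comparison} we show that the singular terms drop out of the differential inequality for $v_\lambda$, and we deduce weak and strong comparison principles.
\item[(iii)] In Section \ref{symmetry} we lower the plane until it meets the matter or the midpoint of $H_1$. In Section \ref{proofs} we use $(H_3)$ and $(H_4)$ to show that the solution is symmetric in that position.
\end{itemize}

\section{Notations}

From now on $(u,\omega)$ is a solution of \eqref{problem} satisfying $(H_1)$ and $(H_2)$, with $H\cup K\ne\emptyset$. For $\lambda\in\R$ let
\[
T_\lambda=\{z=\lambda\},\qquad \Sigma_\lambda=\{z>\lambda\},\qquad x^\lambda=(x_1,x_2,2\lambda-z),\qquad f^\lambda(x)=f(x^\lambda).
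\]
Let $c_i=(a_i+b_i)/2$. The last position of the moving plane will be
\[
\lambda_0=\max\{z: x\in Z\},\qquad\text{where } Z=K\cup\{c_1\e,\dots,c_n\e\}.
\]
Outside $\Gamma$ we define
\[
V=\frac{\nabla\omega}{F},\qquad v_\lambda=\frac{F^\lambda+|\omega^\lambda-\omega|}{F}-1 .
\]
The Killing field $\partial_t+\Omega\,\partial_\varphi$ is timelike exactly where $|\Omega-\omega|<F$. Thus $v_\lambda(x)\le0$ says that every such field which is timelike at $x^\lambda$ is timelike at $x$. The function $v_\lambda$ is locally Lipschitz outside $\Gamma$, is larger than $-1$, and vanishes on $T_\lambda\setminus\Gamma$. By \eqref{decomposition},
\begin{equation}\label{vsplit}
1+v_\lambda=e^{u_0^\lambda-u_0}\,e^{w^\lambda-w}+\rho\,e^{-u}|\omega^\lambda-\omega| .
\end{equation}
Finally, for $k\geq2$ let $\chi_k$ be equal to $0$ for $\rho\le k^{-2}$, equal to $1$ for $\rho\ge k^{-1}$, and affine in $\log\rho$ in between. For each $R>0$,
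\begin{equation}\label{capacity}
\int_{B_R}|\nabla\chi_k|^2\,dx\le\frac{4\pi R}{\log k}\to0\qquad\text{as }k\to\infty .
\end{equation}

\section{Monotonicity properties of $u_0$}\label{singular}

Integrating in \eqref{decomposition} we find
\begin{equation}\label{explicit}
e^{u_{0,i}(x)}=\frac{|x-a_i\e|+|x-b_i\e|-(b_i-a_i)}{|x-a_i\e|+|x-b_i\e|+(b_i-a_i)} .
\end{equation}
Hence $e^u$ is continuous in $\R^3$ and vanishes exactly on $H$.

\begin{prop}\label{u0}
If $\lambda\ge\lambda_0$, then $u_0^\lambda\le u_0$ in $\Sigma_\lambda\setminus\Gamma$.
\end{prop}

\begin{proof}
We may assume $n\ge1$. Let $m$ be the characteristic function of $\bigcup_i[a_i,b_i]$. Splitting the integral in \eqref{decomposition} at $\zeta=\lambda$, we get
\[
u_0(x)-u_0(x^\lambda)=\int_\lambda^\infty\big(m(2\lambda-\zeta)-m(\zeta)\big)\Big(\frac1{|x-\zeta\e|}-\frac1{|x^\lambda-\zeta\e|}\Big)\,d\zeta .
\]
The second factor is positive for $x\in\Sigma_\lambda$. If $\zeta>\lambda\ge c_1$ and $m(\zeta)=1$, then $\zeta\le b_1$ and $2\lambda-\zeta\in[a_1,b_1]$. So the first factor is nonnegative.
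\end{proof}

Together with the regularity of $w$, this gives the bounds that we need.

\begin{prop}\label{bounds}
We have $V\in L^\infty(\R^3)\cap L^3(\R^3)$. For each $\lambda\ge\lambda_0$ there is $C_\lambda$ such that
\begin{equation}\label{upper}
v_\lambda(x)\le\frac{C_\lambda}{1+|x|}\qquad\text{in }\Sigma_\lambda\setminus\Gamma .
\end{equation}
\end{prop}

\begin{proof}
Away from $H$ the field $V=\rho e^{-u}\nabla\omega$ is locally bounded, and it is $O(|x|^{-2})$ at infinity. Near $H_i$,
\[
V=\rho\,(\theta_i\nabla u_0+\theta_i\nabla w+\nabla\theta_i),\qquad |\nabla u_0|\le\int_\R\frac{d\zeta}{\rho^2+(z-\zeta)^2}=\frac\pi\rho .
\]
This proves the first claim.

By Proposition \ref{u0}, the first term on the right of \eqref{vsplit} is at most $e^{w^\lambda-w}\le1+C/(1+|x|)$. The second term is $O(|x|^{-1})$ at infinity, and it is locally bounded away from $H\cap\overline{\Sigma_\lambda}$. This set and its reflection are contained in $H_1$. Hence, for $x\in\Sigma_\lambda\setminus\Gamma$ close to it, $(H_1)$ and Proposition \ref{u0} give
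\[
|\omega^\lambda-\omega|\le C\big(e^{u^\lambda}+e^u\big)\le C'e^u ,
\]
so that the second term is bounded there too.
\end{proof}

\section{Comparison principles}\label{comparison}

We begin with an elementary inequality. The vector $\ell$ stands for $\nabla F/F$, which is unbounded; the point is that it does not appear on the right.

\begin{lem}\label{algebra}
Let $0<\bar q\le q$ and $\xi,\ell,W\in\R^3$. Then
\[
\frac{|\xi+q\ell+W|^2}{\bar q}-2\ell\cdot(\xi+W)-q\big(|\ell|^2+|W|^2\big)\ \ge\ -2|W||\xi|-2|W|^2(q-1)^+ .
\]
\end{lem}

\begin{proof}
The left-hand side does not increase if $\bar q$ is replaced by $q$. The terms containing $\ell$ then cancel, and what remains is
\[
G=\frac{|\xi+W|^2}{q}-q|W|^2 .
\]
If $q\le1$, then $G\ge|\xi+W|^2-|W|^2\ge-2|W||\xi|$. If $q>1$, then $G\ge-2|W||\xi|-(q-q^{-1})|W|^2$, and $q-q^{-1}\le2(q-1)$.
\end{proof}

\begin{lem}\label{inequality}
If $\lambda\ge\lambda_0$, then in the weak sense
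\begin{equation}\label{key}
-\Delta v_\lambda\le2|V|\,|\nabla v_\lambda|+2|V|^2\,v_\lambda^+\qquad\text{in }\Sigma_\lambda\setminus\Gamma .
\end{equation}
\end{lem}

\begin{proof}
Since $K\cap\Sigma_\lambda=\emptyset$, elliptic regularity shows that $F$ and $\omega$ are smooth in $\Sigma_\lambda\setminus\Gamma$. With $\ell=\nabla F/F$, they satisfy there
\begin{equation}\label{vacuum}
\Delta F=F\big(|\ell|^2+|V|^2\big),\qquad\Delta\omega=2F\,\ell\cdot V .
\end{equation}
Since $S_\pm\ge0$, the reflected functions satisfy
\begin{equation}\label{reflected}
\Delta(F^\lambda\pm\omega^\lambda)\ge\frac{|\nabla(F^\lambda\pm\omega^\lambda)|^2}{F^\lambda}.
\end{equation}
Define the locally Lipschitz functions
\[
q_\pm=\frac{F^\lambda\pm(\omega^\lambda-\omega)}{F},\qquad \bar q=\frac{F^\lambda}{F},\qquad q=\max\{q_+,q_-\}=1+v_\lambda ,
\]
and note that $0<\bar q\le q$. We substitute $F^\lambda\pm\omega^\lambda=Fq_\pm\pm\omega$ in \eqref{reflected}, use \eqref{vacuum} and divide by $F$. This gives $\Delta q_\pm\ge f_\pm$, where
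\[
f_\pm=\frac{|\nabla q_\pm+q_\pm\ell\pm V|^2}{\bar q}-2\ell\cdot(\nabla q_\pm\pm V)-q_\pm\big(|\ell|^2+|V|^2\big)
\]
is locally bounded in $\Sigma_\lambda\setminus\Gamma$.

We pass to the maximum as in Kato's inequality. Let $0\le\phi\in C_c^\infty(\Sigma_\lambda\setminus\Gamma)$ and $\sigma=\min\{(q_+-q_-)^+/\varepsilon,1\}$. Test the two inequalities with $\sigma\phi$ and $(1-\sigma)\phi$ and add them. Since $\nabla\sigma\cdot\nabla(q_+-q_-)\ge0$, we obtain
\[
-\int\big(\sigma\nabla q_++(1-\sigma)\nabla q_-\big)\cdot\nabla\phi\,dx\ge\int\big(\sigma f_++(1-\sigma)f_-\big)\phi\,dx .
\]
Letting $\varepsilon\to0$ gives $\Delta q\ge f$, where $f=f_+$ on $\{q_+>q_-\}$ and $f=f_-$ on $\{q_+\le q_-\}$. Almost everywhere on these two sets $\nabla q$ equals $\nabla q_+$ and $\nabla q_-$ respectively. Lemma \ref{algebra}, with $\xi=\nabla q$ and $W=\pm V$, now yields \eqref{key}.
\end{proof}

In the next proof the axis is removed by a capacity argument, as is done for other singular problems in \cite{Sci}.

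\begin{prop}[Weak Comparison Principle in small domains]\label{weak}
For $\lambda\ge\lambda_0$ let $A_\lambda=\{x\in\Sigma_\lambda\setminus\Gamma: v_\lambda(x)>0\}$. There is an absolute constant $\delta>0$ such that, if $\|V\|_{L^3(A_\lambda)}\le\delta$, then $v_\lambda\le0$ in $\Sigma_\lambda\setminus\Gamma$.
\end{prop}

\begin{proof}
Let $C_S$ be the constant in the Sobolev inequality $\|y\|_6\le C_S\|\nabla y\|_2$ in $\R^3$, and take $\delta=1/(4C_S)$. Let $\eta_R$ be a cut-off function equal to $1$ in $B_R$, supported in $B_{2R}$, with $|\nabla\eta_R|\le2/R$. Extend $v_\lambda^+$ by zero below $T_\lambda$ and put
\[
\eta=\eta_R\chi_k,\qquad y=\eta\,v_\lambda^+,\qquad D=\|\nabla y\|_2,\qquad E=\|v_\lambda^+\nabla\eta\|_2 .
\]
The function $\eta^2v_\lambda^+$ is Lipschitz, has compact support disjoint from $\Gamma$, and vanishes on $T_\lambda$. It is therefore an admissible test function in \eqref{key}, and we get
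\[
D^2-E^2\le2\int|V|\,y\,\big(|\nabla y|+v_\lambda^+|\nabla\eta|\big)\,dx+2\int|V|^2y^2\,dx .
\]
By the H\"older and Sobolev inequalities, $\|Vy\|_2\le\delta C_SD=D/4$. Hence
\[
D^2\le E^2+\tfrac12D(D+E)+\tfrac18D^2,
\]
which implies $D\le3E$. By \eqref{upper} and \eqref{capacity}, $\limsup_{k\to\infty}E\le CR^{-1/2}$ for $R$ large. Fatou's lemma then gives $\|v_\lambda^+\|_{L^6(B_R)}\le CR^{-1/2}$, and we let $R\to\infty$.
\end{proof}

\begin{lem}[Strong Comparison Principle]\label{strong}
Let $\lambda\ge\lambda_0$ and assume that $v_\lambda\le0$ in $\Sigma_\lambda\setminus\Gamma$. Then either $u$ and $\omega$ are even with respect to $T_\lambda$, or for every $R>0$ there is $c>0$ such that
\begin{equation}\label{hopf}
v_\lambda\le-c\,(z-\lambda)\qquad\text{in }(\Sigma_\lambda\cap B_R)\setminus\Gamma .
\end{equation}
\end{lem}

\begin{proof}
Put $p=-v_\lambda$, so that $0\le p<1$. Test \eqref{key} with $(1-p)\eta^2$, where $\eta=\phi\chi_k$ and $0\le\phi\in C_c^\infty(\Sigma_\lambda)$. This gives
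\[
\|\eta\nabla p\|_2\le2\|\nabla\eta\|_2+2\|V\eta\|_2 .
\]
By \eqref{capacity} it follows that $p\in H^1_{loc}(\Sigma_\lambda)$. Testing \eqref{key} with $\phi\chi_k$ and letting $k\to\infty$, we then obtain
\[
-\Delta p+b\cdot\nabla p\ge0\qquad\text{in the whole of }\Sigma_\lambda ,
\]
where $b=2|V|\nabla p/|\nabla p|$, with $b=0$ where $\nabla p=0$. The field $b$ is bounded by Proposition \ref{bounds}. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, either $p\equiv0$, or $p$ has a positive essential lower bound on each compact subset of $\Sigma_\lambda$.

In the second case we use Hopf's barrier. Let $x_0$ vary in a bounded subset of $T_\lambda\setminus\Gamma$, let $0<\varepsilon<1$, and set
\[
\bar x=x_0+(1+\varepsilon)\e,\qquad \psi(x)=e^{-\alpha|x-\bar x|^2}-e^{-\alpha},\qquad\alpha=6+4\|V\|_\infty .
\]
In the annulus $\frac12<|x-\bar x|<1$ we have $-\Delta\psi+b\cdot\nabla\psi\le0$. By the weak maximum principle \cite[Theorem 8.1]{GT}, $p\ge c_0\psi$ there, with $c_0>0$ independent of $x_0$ and $\varepsilon$. Letting $\varepsilon\to0$ we find $p(x_0+h\e)\ge c_0\alpha e^{-\alpha}h$ for $0<h<\frac12$. Together with the lower bound on compact sets, this proves \eqref{hopf}.

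It remains to consider the case $v_\lambda\equiv0$. Suppose that $\omega^\lambda>\omega$ in some ball contained in $\Sigma_\lambda\setminus\Gamma$, and put $P=F+\omega$. In that ball $F^\lambda+\omega^\lambda=P$ and $F^\lambda<F$. By \eqref{problem} and \eqref{reflected},
\[
\frac{|\nabla P|^2}{F}=\Delta P\ge\frac{|\nabla P|^2}{F^\lambda},
\]
so $P$ is constant in the ball. Now $P$ solves the linear equation $\Delta P=(\nabla P/F)\cdot\nabla P$, with smooth coefficients, in the connected set $\Sigma_\lambda\setminus\Gamma$. By unique continuation \cite{Aro} it is constant there. This is impossible, since $P\to+\infty$ at the points of $\Gamma\setminus H$. The same argument with $F-\omega$ excludes $\omega^\lambda<\omega$. Thus $\omega^\lambda=\omega$, and then $F^\lambda=F$.
\end{proof}

\section{Symmetry}\label{symmetry}

\begin{lem}\label{even}
If $u$ and $\omega$ are even with respect to $T_\lambda$ for some $\lambda\ge\lambda_0$, then $\lambda=\lambda_0$ and $Z\subset T_{\lambda_0}$. In particular $n\le1$.
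\end{lem}

\begin{proof}
The set $H$ is the zero set of $e^u$, and $S_\pm$ are determined by $(u,\omega)$ through \eqref{problem}. Hence $H$ and $K$ are symmetric with respect to $T_\lambda$, and so is $Z$. Since $Z$ is nonempty and contained in $\{z\le\lambda_0\}$, the claim follows.
\end{proof}

The next result uses neither $(H_3)$ nor $(H_4)$.

\begin{prop}\label{planes}
For every $\lambda\ge\lambda_0$ we have $v_\lambda\le0$ in $\Sigma_\lambda\setminus\Gamma$. Moreover \eqref{monotone} holds.
\end{prop}

\begin{proof}
Define
\[
\Lambda=\{\lambda\ge\lambda_0: v_s\le0\text{ in }\Sigma_s\setminus\Gamma\text{ for all }s\ge\lambda\}.
\]
Since $V\in L^3(\R^3)$, we have $\|V\|_{L^3(\Sigma_\lambda)}\le\delta$ for $\lambda$ large. Hence $\Lambda\ne\emptyset$ by Proposition \ref{weak}. Let $\bar\lambda=\inf\Lambda$. For $x\notin\Gamma$ the value $v_\lambda(x)$ is continuous in $\lambda$, so $\bar\lambda\in\Lambda$.

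Suppose that $\bar\lambda>\lambda_0$. By Lemmas \ref{strong} and \ref{even}, $v_{\bar\lambda}<0$ in $\Sigma_{\bar\lambda}\setminus\Gamma$. Thus any fixed point outside $\Gamma\cup T_{\bar\lambda}$ lies outside $A_\lambda$ once $\lambda$ is close enough to $\bar\lambda$. By dominated convergence,
\[
\|V\|_{L^3(A_\lambda)}\to0\qquad\text{as }\lambda\uparrow\bar\lambda .
\]
Proposition \ref{weak} then gives $v_\lambda\le0$ for all $\lambda<\bar\lambda$ close to $\bar\lambda$, against the definition of $\bar\lambda$. Hence $\bar\lambda=\lambda_0$.

Now let $\lambda>\lambda_0$ and $x\in T_\lambda\setminus\Gamma$. By Lemmas \ref{strong} and \ref{even}, \eqref{hopf} holds. On the other hand $F$ and $\omega$ are smooth near $x$, so that
\[
v_\lambda(x+h\e)=-2h\,\frac{\partial_zF-|\partial_z\omega|}{F}(x)+o(h)\qquad\text{as }h\to0^+ .
\]
This gives \eqref{monotone}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{nodust}}\label{proofs}

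\begin{proof}[Proof of Theorem \ref{main}]
Let $\lambda=\lambda_0$. In view of Proposition \ref{planes} and Lemmas \ref{strong} and \ref{even}, it is enough to show that \eqref{hopf} cannot hold for every $R$. Assume that it does. By the definition of $\lambda_0$, one of the following two cases occurs.

\emph{The plane $T_{\lambda_0}$ contains a point $x_0\in K$.} Since $x_0\notin H$, the right-hand side of \eqref{vsplit} is continuous near $x_0$, axis included. For small $h>0$ we may therefore evaluate \eqref{hopf} at $x_0+h\e$:
\[
e^{-\delta_hu(x_0)}+\rho\,e^{-u(x_0+h\e)}|\delta_h\omega(x_0)|\le1-ch .
\]
We use $e^{-s}\ge1-s$ and the Lipschitz continuity of $u$ and $\omega$ near $x_0$ to get
\[
\delta_hu(x_0)-\rho\,e^{-u(x_0)}|\delta_h\omega(x_0)|\ge ch-O(h^2).
\]
This contradicts $(H_4)$.

\emph{We have $n\geq1$ and $\lambda_0=c_1$.} Then $u_{0,1}$ is even with respect to $T_\lambda$, so that
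\[
1+v_\lambda\ge e^{u^\lambda-u}=e^{w_1^\lambda-w_1}.
\]
Let $x\to b_1\e$ with $x\notin\Gamma$. The function $w_1$ is continuous near $H_1$, so by $(H_3)$ the right-hand side tends to $1$. But \eqref{hopf} gives $\limsup v_\lambda\le-c\,(b_1-c_1)<0$, again a contradiction.
\end{proof}

If $(u,\omega)$ comes from a spacetime, the reflection is an isometry of \eqref{metric}. Indeed, one of the remaining Einstein equations is
\[
\partial_z\Big(\mu+\frac u2\Big)=\frac\rho2\big(\partial_\rho u\,\partial_zu-F^{-2}\partial_\rho\omega\,\partial_z\omega\big).
\]
Its right-hand side is odd with respect to $T_{\lambda_0}$, so $\mu$ is even.

\begin{proof}[Proof of Theorem \ref{nodust}]
We check that a regular dust spacetime satisfies \eqref{problem}, $(H_3)$ and $(H_4)$.

Let $\beta=(\Omega-\omega)/F$ be the velocity of the dust. Since $U$ is timelike, $|\beta|<1$. The Einstein equations for $u$ and $\omega$ (see \cite{Bar,MAKNP}) are
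\[
\Delta u=|V|^2+8\pi e^{2\mu}\epsilon\,\frac{1+\beta^2}{1-\beta^2},\qquad
F\operatorname{div}\Big(\frac{\nabla\omega}{F^2}\Big)=-16\pi e^{2\mu}\epsilon\,\frac{\beta}{1-\beta^2}.
\]
Outside $\Gamma$ we have $\Delta u=\Delta\log F$. Taking the sum and the difference of the two equations, we obtain \eqref{problem} with
\begin{equation}\label{sources}
S_\pm=8\pi e^{2\mu}\epsilon\,\frac{(1\mp\beta)^2}{1-\beta^2}\ge0 .
\end{equation}

The dust moves on geodesics. Hence, almost everywhere in $\{\epsilon>0\}$, the $z$-derivative of $e^u-\rho^2e^{-u}(\Omega-\omega)^2$ at fixed $\Omega$ vanishes. That is,
\begin{equation}\label{geodesic}
(1+\beta^2)\,\partial_zu+2\beta\,\rho e^{-u}\,\partial_z\omega=0 .
\end{equation}
It follows that $|\partial_zu|\le\rho e^{-u}|\partial_z\omega|$ there. By continuity this inequality holds at every point of $K$, which gives $(H_4)$.

By \eqref{explicit}, as we approach an interior point of $H_i$ the function $\rho^2e^{-u}$ tends to
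\[
X(z)=4(z-a_i)(b_i-z)\,e^{-w_i(z\e)} .
\]
The surface gravity of the horizon is $\kappa_i=e^{-\mu}X^{-1/2}$, and it is a positive constant \cite{Car}. The metric of a section of the horizon is thus
\[
\frac{dz^2}{\kappa_i^2X}+X\,d\varphi^2 .
\]
Its total angle at each of the two poles is $4\pi\kappa_i(b_i-a_i)e^{-w_i}$, with $w_i$ evaluated at that pole. Both angles equal $2\pi$, so $(H_3)$ holds.

If $H\cup K\neq\emptyset$, Theorem \ref{main} shows that $n\le1$ and that $K$ lies in a plane. Thus in every case $n\le 1$ and $K$ has measure zero. By \eqref{sources}, $\epsilon=0$ almost everywhere.
\end{proof}

For several dust streams one adds the corresponding sources \eqref{sources}. For a thin layer, $\epsilon$ is a surface measure and \eqref{geodesic} is imposed on the means of the one-sided derivatives. These means are the limits of $\delta_hu/2h$ and $\delta_h\omega/2h$, which is the reason for the form of $(H_4)$.

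\begin{thebibliography}{99}

\bibitem{Aro} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. 36 (1957), 235--249.

\bibitem{BW} R. Bach, H. Weyl, \emph{Neue L\"osungen der Einsteinschen Gravitationsgleichungen}, Math. Z. 13 (1922), 134--145.

\bibitem{Bar} J. M. Bardeen, \emph{Rapidly rotating stars, disks, and black holes}, in: Black Holes (Les Houches 1972), Gordon and Breach, 1973.

\bibitem{BN} H. Berestycki, L. Nirenberg, \emph{On the method of moving planes and the sliding method}, Bol. Soc. Brasil. Mat. 22 (1991), 1--37.

\bibitem{Bon} W. B. Bonnor, \emph{A rotating dust cloud in general relativity}, J. Phys. A 10 (1977), 1673--1677.

\bibitem{BM} G. L. Bunting, A. K. M. Masood-ul-Alam, \emph{Nonexistence of multiple black holes in asymptotically Euclidean static vacuum space-time}, Gen. Relativity Gravitation 19 (1987), 147--154.

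\bibitem{CD} A. Canino, M. Degiovanni, \emph{A variational approach to a class of singular semilinear elliptic equations}, J. Convex Anal. 11 (2004), 147--162.

\bibitem{CGS} A. Canino, M. Grandinetti, B. Sciunzi, \emph{Symmetry of solutions of some semilinear elliptic equations with singular nonlinearities}, J. Differential Equations 255 (2013), 4437--4447.

\bibitem{Cap} A. Caporali, \emph{Non-existence of stationary, axially symmetric, asymptotically flat solutions of the Einstein equations for dust}, Phys. Lett. A 66 (1978), 5--7.

\bibitem{Car} B. Carter, \emph{Black hole equilibrium states}, in: Black Holes (Les Houches 1972), Gordon and Breach, 1973.

\bibitem{Cha} S. Chandrasekhar, \emph{The Kerr metric and stationary axisymmetric gravitational fields}, Proc. Roy. Soc. London A 358 (1978), 405--420.

\bibitem{CC} P. T. Chru\'sciel, J. L. Costa, \emph{On uniqueness of stationary vacuum black holes}, Ast\'erisque 321 (2008), 195--265.

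\bibitem{GNN} B. Gidas, W.-M. Ni, L. Nirenberg, \emph{Symmetry and related properties via the maximum principle}, Comm. Math. Phys. 68 (1979), 209--243.

\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{Gur} N. G\"urlebeck, \emph{The interior solution of axially symmetric, stationary and rigidly rotating dust configurations}, Gen. Relativity Gravitation 41 (2009), 2687--2696.

\bibitem{LT} Y. Y. Li, G. Tian, \emph{Nonexistence of axially symmetric, stationary solution of Einstein vacuum equation with disconnected symmetric event horizon}, Manuscripta Math. 73 (1991), 83--89.

\bibitem{Lic} L. Lichtenstein, \emph{Gleichgewichtsfiguren rotierender Fl\"ussigkeiten}, Springer, 1933.

\bibitem{Lin} L. Lindblom, \emph{On the symmetries of equilibrium stellar models}, Philos. Trans. Roy. Soc. London A 340 (1992), 353--364.

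\bibitem{MAKNP} R. Meinel, M. Ansorg, A. Kleinw\"achter, G. Neugebauer, D. Petroff, \emph{Relativistic Figures of Equilibrium}, Cambridge University Press, 2008.

\bibitem{NH} G. Neugebauer, J. Hennig, \emph{Stationary two-black-hole configurations: a non-existence proof}, J. Geom. Phys. 62 (2012), 613--630.

\bibitem{NM} G. Neugebauer, R. Meinel, \emph{General relativistic gravitational field of a rigidly rotating disk of dust: solution in terms of ultraelliptic functions}, Phys. Rev. Lett. 75 (1995), 3046--3047.

\bibitem{Pf} H. Pfister, \emph{Do rotating dust stars exist in general relativity?}, Classical Quantum Gravity 27 (2010), 105016.

\bibitem{Rob} D. C. Robinson, \emph{Uniqueness of the Kerr black hole}, Phys. Rev. Lett. 34 (1975), 905--906.

\bibitem{Sci} B. Sciunzi, \emph{On the moving plane method for singular solutions to semilinear elliptic equations}, J. Math. Pures Appl. 108 (2017), 111--123.

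\bibitem{W2} G. Weinstein, \emph{On the force between rotating co-axial black holes}, Trans. Amer. Math. Soc. 343 (1994), 899--906.

\end{thebibliography}

\end{document}
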